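\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem{Thm}[Lemma]{Theorem}
\newtheorem{Cor}[Lemma]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathsf E}
\newcommand{\Prob}{\mathsf P}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\St}{\mathcal S}
\newcommand{\Col}{\mathcal C}
\newcommand{\Hi}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Oloc}{O_{\mathrm{loc}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Scattering of long water waves]{Rayleigh scattering and diffusion of long water waves over random topography}
\author{Claude}
\date{Autonomous unpublished manuscript}

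\begin{abstract}
We consider long gravity waves in a three-dimensional fluid whose bottom is a stationary random field varying on the scale of the depth. The equations are those of linearized potential theory. The amplitude of the bottom is small, but it stays fixed while the wavenumber $\e$ tends to zero. We show that homogenization breaks down at times of order $\e^{-3}$, which is the time scale of the KdV and KP models, and we determine what replaces it. The mean wave is damped according to Rayleigh's cubic law. Its dispersion is created by the disorder, and exceeds the Boussinesq dispersion by a factor of order $\log(1/\e)$. The energy density converges in probability to the solution of a radiative transport equation and, at later times up to $\e^{-3-c}$, to the solution of a heat equation. All coefficients are given by the homogenized depth and by the covariance tensor of its fluctuations. The problem has no vanishing coupling constant. The proof creates one by passing to the resolvent of the Dirichlet--Neumann operator at the scale of the wave.
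\end{abstract}
\maketitle

\section{Introduction}

Long ocean waves travel over a bed that is known only statistically, and one would like to replace this bed by a few effective coefficients. De Bouard, Craig, D\'{\i}az-Espinosa, Guyenne \& Sulem \cite{BCDGS}, following Rosales \& Papanicolaou \cite{RP}, examined the question for a two-dimensional fluid, with waves of length $1/\e$ and a bottom of amplitude $\e$. Their consistency analysis shows that random effects survive in the KdV limit and are governed by the variance $\sigma_\beta^2$ of the bottom. It also shows that at this amplitude the attenuation of the mean wave is too weak to compete with dispersion.

A real sea bed varies in two horizontal directions, and its amplitude is not tied to the wavelength. Rayleigh's argument then predicts scattering at a rate $\e^3$, which is exactly the rate of dispersion in the long wave models. In this paper we give a rigorous description of this regime for the linearized equations, in a random medium that does not depend on $\e$.

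Our results cover three ranges of time. For $t\ll\e^{-3}$ the solution stays close in energy norm to a deterministic wave. The leading dispersive correction to this wave has relative size $\e^2\log(1/\e)$, and it is determined by the statistics of the bottom. For $t\sim\e^{-3}$ the deterministic wave decays and passes its energy to a random field, so that no deterministic long wave equation approximates the solution. The energy density is nevertheless deterministic in the limit, and it solves a linear Boltzmann equation. For $\e^{-3}\ll t\le\e^{-3-c}$ the energy diffuses.

The approach rests on one observation. If $G$ is the Dirichlet--Neumann operator, then $B=(1+\e^{-2}G)^{-1}$ has the same spectral projections as $G$, and it is a \emph{weakly} random operator. It is local on the scale of the wavelength, and its fluctuations are of size about $\e$, because one square wavelength contains $\e^{-2}$ independent pieces of the bottom. Homogenization is used only to describe $B$, which is an elliptic problem. The long time behavior is then obtained from self-consistent equations for the resolvent of $B$. The dispersion law comes from an exact differential identity in the parameter $\e$.

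The transport equation for waves over an irregular bed goes back to Hasselmann (1966) \cite{Ha} and Long (1973) \cite{Lo}. See also Ardhuin \& Herbers (2002) \cite{AH}, and Pihl, Mei \& Hancock (2002) \cite{PMH} for the damping of the mean wave. These derivations are formal expansions in the amplitude of the bottom. Long wave models over random or rough bottoms are derived, and their consistency is studied, in Craig, Guyenne \& Sulem (2009) \cite{CGS}, Craig, Lannes \& Sulem (2012) \cite{CLS} and Gloria \& Lee (2026) \cite{GL}.

Rigorous results on long time propagation come from two directions. When the strength of the disorder tends to zero, kinetic limits were proved by Spohn (1977) \cite{Sp} and Erd\H{o}s \& Yau (2000) \cite{EY} for Schr\"odinger operators, and by Lukkarinen \& Spohn (2007) \cite{LS} and Butz (2015) \cite{Bu} for classical waves. Diffusion was reached by Erd\H{o}s, Salmhofer \& Yau (2008) \cite{ESY} and by Black, Drogin \& Hern\'andez (2025) \cite{BDH}. In a fixed medium, the long time homogenization of acoustic operators by Benoit \& Gloria (2019) \cite{BG} and Duerinckx, Gloria \& Ruf (2024) \cite{DGR} allows any contrast. In two dimensions, however, these corrector expansions stop at about $\e^{-1}$ wave periods, whereas scattering takes $\e^{-2}$ periods. We know of no earlier result that reaches the scattering time in a fixed medium.

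Several ideas below are borrowed. The combination of the noncommutative Khintchine inequality, restriction estimates and Gaussian concentration, used to close self-consistent equations, is that of \cite{BDH}, where the operator is linear in a Gaussian potential. To treat our nonlinear dependence on the noise we use second derivatives, in the spirit of Chatterjee \cite{Ch}. The covariance tensor is that of Mourrat \& Otto \cite{MO} and Duerinckx, Gloria \& Otto \cite{DGO}. Neumann series in $L^r$ are a classical tool at small contrast; see for instance Bourgain \cite{Bo}.

The paper is organized as follows. Section~2 gives the equations and the main theorems. Section~3 studies $B$ and its resolvent. Section~4 treats the mean wave, and Section~5 the kinetic and diffusive regimes. Section~6 draws consequences for deterministic models and lists what is not proved.

\section{Hamiltonian formulation}

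\subsection{Hamilton equations}
We take units in which gravity and the reference depth equal one. The fluid at rest occupies $\{(x,y)\in\R^2\times\R:-1+\kappa\beta(x)<y<0\}$. The Dirichlet--Neumann operator $G$ is the nonnegative self-adjoint operator on $L^2(\R^2)$ with quadratic form
\[
\la\xi,G\xi\ra=\inf\Big\{\int|\nabla\Phi|^2\,dx\,dy:\ \Phi(\cdot,0)=\xi\Big\}.
\]
The quadratic part of the water wave Hamiltonian is $\frac12\int(\eta^2+\xi G\xi)\,dx$, and it gives $\partial_t\eta=G\xi$, $\partial_t\xi=-\eta$. The complex amplitude $\psi=\eta+i\sqrt G\,\xi$ therefore satisfies
\[
i\partial_t\psi=\sqrt G\,\psi ,
\]
and the energy is $\frac12\|\psi\|^2$. Inner products are antilinear in the first slot. We write $D=-i\nabla$, $e_k=e^{ik\cdot X}$, $\la k\ra=(1+|k|^2)^{1/2}$ and $\hat f(k)=\la e_k,f\ra$.

\subsection{The random bottom and the effective coefficients}
The field $\beta$ is a stationary functional of a Gaussian white noise on $\R^2$. We denote by $\D_s$ the Malliavin derivative with respect to the noise at the point $s$, and by $\N\ge0$ the Ornstein--Uhlenbeck operator. Our assumption is the following.

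\smallskip\noindent
{\bf (H)} $\beta(x)$ and $\nabla\beta(x)$ are twice Malliavin differentiable. Together with their first and second Malliavin derivatives, they are almost surely bounded by $1$. Moreover $\D_s\beta(x)=0$ for $|x-s|>1$, and
\[
\sigma_\beta^2:=\int_{\R^2}\operatorname{Cov}(\beta(0),\beta(x))\,dx>0 .
\]
An example is a small multiple of $\rho*\tanh(\rho*\text{noise})$, where $\rho\ge0$ is a smooth bump supported in $|x|<1/2$.

Fix a smooth function $\theta(y)$ with $\theta(-1)=1$ and $\theta=0$ on $[-\frac12,0]$. The map $(x,y)\mapsto(x,y+\kappa\beta(x)\theta(y))$ sends the flat layer $-1<y<0$ onto the fluid. It turns the Dirichlet integral into $\int\mathbf a\nabla\Phi\cdot\nabla\Phi$, where
\[
\mathbf a=I+V=\begin{pmatrix}J I_2&-\kappa\theta\nabla\beta\\-\kappa\theta\nabla\beta^{\top}&(1+\kappa^2\theta^2|\nabla\beta|^2)/J\end{pmatrix},\qquad J=1+\kappa\beta\theta'.
\]
Thus $|V|\le C\kappa$, and $V=0$ for $y\ge-\frac12$. We regard $V(x)$ as an operator on $\Hi=L^2((-1,0);\mathbb C^3)$.

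Stationary $\Hi$-valued fields are identified with elements of $L^2(\Prob;\Hi)$. Let $\Pi$ be the orthogonal projection onto the closure of the gradients $(\nabla_x\Phi,\partial_y\Phi)$ of stationary potentials. The steady flow with mean potential gradient $k\in\R^2$ is $Uk=(1+\Pi V)^{-1}(k,0)$, and the homogenized dispersion relation is
\begin{equation}\label{omega}
\omega(k)^2=\E\la Uk,\mathbf aUk\ra_\Hi=|k|^2+\E\la(k,0),VUk\ra_\Hi .
\end{equation}
This is a positive definite quadratic form, equal to $|k|^2(1+O(\kappa))$. The fluctuations are measured by
\[
\Theta(k,k')=\int_{\R^2}\la U(x)k,\D_0V(x)\,U(x)k'\ra_\Hi\,dx,\qquad
Q(k,k')=\E\big[\Theta\,(1+\N)^{-1}\Theta\big].
\]
The function $Q$ is nonnegative, symmetric, and quadratic in each argument. We shall see in Lemma~\ref{L:cov} that
\begin{equation}\label{Qexp}
Q(k,k')=\kappa^2\sigma_\beta^2(k\cdot k')^2+O(\kappa^3)|k|^2|k'|^2 .
\end{equation}
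Define
\[
\chi(k)=\frac1{(2\pi)^2}\int_{S^1}\frac{Q(k,u)}{\omega(u)^4}\,du,\qquad \nu(k)=\frac\pi2\,\omega(k)\chi(k),
\]
\[
\Col g(k)=\frac1{8\pi\omega(k)^2}\int Q(k,k')\,\big(g(k')-g(k)\big)\,\delta\big(\omega(k')-\omega(k)\big)\,dk' .
\]
Polar coordinates show that $\nu$ is the total jump rate of $\Col$. It is homogeneous of degree three, and to leading order in $\kappa$ it equals $\kappa^2\sigma_\beta^2|k|^3/8$. Finally, let $\la\cdot\ra_\varpi$ be the average over the ellipse $\{\omega=\varpi\}$ with respect to $\delta(\omega(k)-\varpi)\,dk$, and put
\[
\mathbb D(\varpi)=\big\la\nabla\omega\otimes\nabla\omega/\nu\big\ra_\varpi=\varpi^{-3}\,\mathbb D(1).
\]

\subsection{Spatial scaling and the main results}
Put $X=\e x$ and $T=\e t$. Let $G_\e$ be the operator $\e^{-2}G$ written in the variable $X$, and set
\[
H=\sqrt{G_\e},\qquad \psi_\e(T)=e^{-iTH}\psi_0 .
\]
Here $\psi_0\in L^2(\R^2)$ is deterministic. For a hump of water released from rest, $\psi_0$ is the initial elevation. The time $T=\tau/\e^2$ is the physical time $t=\tau/\e^3$.

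In both theorems we assume (H) and fix $\kappa\in(0,\kappa_0]$, where $\kappa_0>0$ depends only on $\sigma_\beta$. All limits are taken as $\e\to0$.

\begin{Thm}\label{T1}
There are real deterministic functions $\omega_\e(k)$ with the following properties.

{\rm(a)} For every $\psi_0\in L^2$, locally uniformly in $\tau\ge0$,
\[
\Big\|\E\,\psi_\e(\tau/\e^2)-\exp\Big(-\frac{i\tau}{\e^2}\,\omega_\e(D)-\frac\tau2\,\nu(D)\Big)\psi_0\Big\|\longrightarrow0 .
\]

{\rm(b)} Locally uniformly in $k\ne0$,
\[
\omega_\e(k)^2=\omega(k)^2\Big(1-\e^2\log(1/\e)\,\big(\chi(k)+o(1)\big)\Big).
\]
\end{Thm}

\begin{Thm}\label{T2}
There is an absolute constant $\gamma>0$ such that the following holds. Let $\psi_0\in L^2$ and $\varphi\in L^1(0,\infty)$. Let $g(X,k)$ be a Schwartz function of $(X,k)$, or of $X$ alone. In the two cases below, with $\psi=\psi_\e(\tau/(\e\vartheta)^2)$,
\[
\int_0^\infty\varphi(\tau)\,\big\la\psi,\,g(\e^2\vartheta X,D)\,\psi\big\ra\,d\tau\longrightarrow
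\int_0^\infty\varphi(\tau)\int g\,f(\tau,dX,dk)\,d\tau\qquad\text{in }L^1(\Prob).
\]

{\rm(a)} If $\vartheta=1$, then $f$ is the solution of
\[
\partial_\tau f+\nabla\omega(k)\cdot\nabla_Xf=\Col f,\qquad f(0)=(2\pi)^{-2}\delta(X)\,|\hat\psi_0(k)|^2 .
\]

{\rm(b)} If $\vartheta=\vartheta(\e)\to0$ and $\vartheta\ge\e^\gamma$, then $f$ is the solution of
\[
\partial_\tau f=\nabla_X\cdot\mathbb D(\omega(k))\nabla_Xf,\qquad f(0)=(2\pi)^{-2}\delta(X)\,\la|\hat\psi_0|^2\ra_{\omega(k)} .
\]
\end{Thm}

The evolution is unitary. It is therefore enough to prove Theorems~\ref{T1}(a) and \ref{T2} for $\hat\psi_0\in C_c^\infty(\R^2\setminus\{0\})$, which we assume from now on.

\section{Homogenization and scale separation}

The object of this section is the operator
\[
B=(1+G_\e)^{-1}=\bar B+W,\qquad\bar B=\E B .
\]
We have $H=F(B)$ with $F(b)=(1/b-1)^{1/2}$. By stationarity $\bar B$ is a Fourier multiplier. We use the same letter for a multiplier and for its symbol.

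\subsection{Gaussian calculus}
From now on $\D_s$ refers to the white noise in the variable $X$. It is $\e^{-1}$ times the original derivative at $s/\e$, so that
\begin{equation}\label{DV}
|\D_sV(X)|\le C\e^{-1}\one_{|X-s|\le\e},\qquad
|\D_{s'}\D_sV(X)|\le C\e^{-2}\one_{|X-s|\le\e}\one_{|X-s'|\le\e}.
\end{equation}
We use three known facts. The first is the covariance identity \cite[Section 2.9]{NP}
\begin{equation}\label{G1}
\E[(Z-\E Z)Z']=\E\int\tilde\D_sZ\;\D_sZ'\,ds,\qquad
\tilde\D_s=(1+\N)^{-1}\D_s=\int_0^\infty e^{-t}e^{-t\N}\D_s\,dt .
\end{equation}
The operator $e^{-t\N}$ is an average, and $\D e^{-t\N}=e^{-t}e^{-t\N}\D$. Hence almost sure bounds on norms of $\D Z$ and $\D\D Z$ pass to $\tilde\D Z$ and $\D\tilde\D Z$.

The second is the Poincar\'e inequality. For $Z$ with values in a Hilbert space and $j\ge2$,
\begin{equation}\label{G2}
\E\|Z-\E Z\|^j\le C_j\,\E\Big(\int\|\D_sZ\|^2ds\Big)^{j/2}.
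\end{equation}
The third is its version for self-adjoint Hilbert--Schmidt operators,
\begin{equation}\label{G3}
\E\operatorname{tr}|Z-\E Z|^j\le C_j\,\E\operatorname{tr}\Big(\int(\D_sZ)^2ds\Big)^{j/2}.
\end{equation}
Both follow from Pisier's inequality \cite[Theorem 2.2]{Pi}. This bounds the moments of any norm of $Z-\E Z$ by those of the derivative of $Z$ in the direction of an independent copy of the noise. For \eqref{G3} one then applies the noncommutative Khintchine inequality \cite{LP}.

We fix a small $\gamma>0$. For a random or deterministic quantity $Z$ we write $Z\prec a$, or $Z=O_\prec(a)$, if
\[
\|Z\|_{L^j(\Prob)}\le C_j\,\e^{-N\gamma}a\quad\text{for all }j<\infty\text{ and all small }\e,
\]
where $N$ is an absolute constant. The value of $N$ increases finitely many times in the proof, and $\gamma$ is chosen so that the final value satisfies $N\gamma<1/4$. The constants $C_j$ may depend on test functions and on compact sets of frequencies.

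Let $\one_m$ be the indicator of the square $m+[0,1)^2$, $m\in\mathbb Z^2$. For an operator $T$ we write, uniformly in $m$ and $n$,
\[
[T]\prec a\ \text{ if }\ \|\one_mT\one_n\|\prec a,\qquad
T=\Oloc(a)\ \text{ if }\ \|\one_mT\one_n\|\prec a\,e^{-c|m-n|}.
\]
Two elementary facts will be used repeatedly.
\begin{itemize}
\item[(L1)] If $T=e^{iq\cdot X}t(D)$ is deterministic and $\Oloc(a)$, then $t$ and each of its derivatives are $\prec a$. Indeed $t(k)=\sum_n\la\one_0e_{k+q},T\one_ne_k\ra$ extends holomorphically to a strip.
\item[(L2)] If $T=\Oloc(a)$ and $\|Z\|\le a'$ almost surely, then $\|\E[TZ]\|\prec aa'$. Indeed Minkowski's and Young's inequalities give $\E\|T^*f\|^2\prec a^2\|f\|^2$ for deterministic $f$.
\end{itemize}

\subsection{Scale separation}

\begin{Lemma}\label{L:der}
If $\kappa$ is small, depending on $\gamma$ only, then almost surely $\|\one_mB\one_n\|\le Ce^{-c|m-n|}$ and
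\begin{align}
\|\one_m\D_sB\one_n\|_\HS&\le C\e^{1-\gamma}e^{-c|m-s|-c|n-s|},\label{H1}\\
\int\|\one_m\D_{s'}\D_sB\one_n\|_\HS\,e^{c|s-s'|}ds&\le C\e^{2-\gamma}e^{-c|m-s'|-c|n-s'|}.\label{H2}
\end{align}
In particular $W=\Oloc(\e)$.
\end{Lemma}

\begin{proof}
Let $\nabla_\e=(\nabla_X,\e^{-1}\partial_y)$. Then $B\phi$ is the trace at $y=0$ of the solution $\Phi$ of
\[
\int\mathbf a\nabla_\e\Phi\cdot\nabla_\e v\,dX\,dy+\int_{y=0}\Phi v\,dX=\int_{y=0}\phi v\,dX\qquad\text{for all }v .
\]
Put $L\phi=\nabla_\e\Phi$. Since $V$ vanishes for $y\ge-\frac12$, we restrict all vector fields to $y<-\frac12$. Let $B_0,L_0$ be the operators for $V=0$. Let $K$ map a field $\mathbf f$ to $\nabla_\e\Phi$, where $\Phi$ solves the problem with $V=0$ and right side $\int\mathbf f\cdot\nabla_\e v$. Then
\begin{equation}\label{LB}
\begin{gathered}
L=(1+KV)^{-1}L_0,\qquad B=B_0-L_0^*VL,\\
\D_sB=-L^*(\D_sV)L,\qquad \D_sL=-(1+KV)^{-1}K(\D_sV)L .
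\end{gathered}
\end{equation}

The operators $K,L_0,B_0$ are Fourier multipliers in $X$. At the wavenumber $k$, the flat problem has the form $\int(k\cdot k\,|\Phi|^2+\e^{-2}|\Phi'|^2)\,dy+|\Phi(0)|^2$. For complex $k$ with $|\Im k|\le c\la\Re k\ra$, its real part controls $\la k\ra^2\|\Phi\|^2+\e^{-2}\|\Phi'\|^2$, uniformly in $\e$. So $K(k)$ is holomorphic and bounded in this region, and Cauchy's estimates give
\[
\|\partial^j K(k+iu)\|\le C_j\la k\ra^{-|j|}\qquad\text{for real }k\text{ and }|u|\le c .
\]
Choose $r>4$ with $4/r<\gamma$, and let $r'$ be the dual exponent. By Mikhlin's theorem for Hilbert space valued functions \cite[Theorem 6.1.6]{BL}, $e^{u\cdot X}Ke^{-u\cdot X}$ is bounded on $L^\rho(\R^2;\Hi)$ for $r'\le\rho\le r$, uniformly in $\e$. For small $\kappa$ the Neumann series converges in these weighted spaces. Taking $u$ parallel to $m-n$, we obtain
\begin{equation}\label{CZ}
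\|\one_m(1+KV)^{-1}\one_n\|_{L^\rho\to L^\rho}+\|\one_mK\one_n\|_{L^\rho\to L^\rho}\le Ce^{-c|m-n|}.
\end{equation}
The same bound holds when $\Hi$ is tensored with any Hilbert space.

The flat solution is $B_0(k)\cosh(\e|k|(y+1))/\cosh(\e|k|)$, with $B_0(k)^{-1}=1+\e^{-1}|k|\tanh(\e|k|)$. Because of the restriction to $y<-\frac12$, this gives
\begin{equation}\label{L0}
|B_0(k)|\le C\la k\ra^{-1},\qquad\|L_0(k)\|\le C\la k\ra^{-1}e^{-c\e|k|}\qquad(|\Im k|\le c).
\end{equation}
The bound on $\one_mB\one_n$ follows from \eqref{LB}, \eqref{CZ} and \eqref{L0}.

Let $L(X)$ be the map $\phi\mapsto(L\phi)(X)\in\Hi$, and put $\ell_\e=\log(1/\e)$. By \eqref{L0} and Plancherel's theorem, $\|L_0(X)\one_n\|_\HS\le C\ell_\e^{1/2}e^{-c|X-n|}$. Applying \eqref{CZ} to functions of $X$ with Hilbert--Schmidt values, we get
\begin{equation}\label{Lr}
\|\one_m(X)\,L(X)\one_n\|_{L^r(dX;\HS)}\le C\ell_\e^{1/2}e^{-c|m-n|}.
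\end{equation}
Now $\one_m\D_sB\one_n=-\int(L(X)\one_m)^*\D_sV(X)\,L(X)\one_n\,dX$. By \eqref{DV} and H\"older's inequality on a disc of radius $\e$, its norm is at most $C\e^{-1}\e^{2-4/r}\ell_\e\,e^{-c|m-s|-c|n-s|}$. This proves \eqref{H1}.

In the same way, $(\D_{s'}V)L\one_n$ has $L^{r'}(dX;\HS)$ norm at most $C\e^{1-4/r}\ell_\e^{1/2}e^{-c|n-s'|}$. Hence, by \eqref{CZ},
\begin{equation}\label{Lrp}
\|\one_m(X)\,\D_{s'}L(X)\one_n\|_{L^{r'}(dX;\HS)}\le C\e^{1-4/r}\ell_\e^{1/2}e^{-c|m-s'|-c|n-s'|}.
\end{equation}
We have
\[
-\D_{s'}\D_sB=L^*(\D_{s'}\D_sV)L+(\D_{s'}L)^*(\D_sV)L+L^*(\D_sV)\D_{s'}L .
\]
In the last two terms use $\int|\D_sV(X)|\,ds\le C\e$, and pair \eqref{Lr} with \eqref{Lrp}. In the first term use $\int|\D_{s'}\D_sV(X)|\,ds\le C\one_{|X-s'|\le\e}$ and \eqref{Lr}. This proves \eqref{H2}, with a smaller $c$. The bound on $W$ follows from \eqref{H1} and \eqref{G2}.
\end{proof}

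The covariance of $W$ is described by the functions
\begin{gather*}
\Theta_\e(k,k')=-\e^{-1}\la e_k,\D_0B\,e_{k'}\ra,\\
\Gamma_q(k,k')=\E\big[\Theta_\e(k',k)\,(1+\N)^{-1}\Theta_\e(k+q,k'+q)\big],\qquad |q|\le1 .
\end{gather*}
Since $\D_0B$ is self-adjoint, $\Gamma_0$ is nonnegative and symmetric. Put $b_0(k)=(1+\omega(k)^2)^{-1}$.

\begin{Lemma}\label{L:cov}
The functions $\bar B(k)$ and $\Gamma_q(k,k')$ extend holomorphically, in all their variables, to strips independent of $\e$. There they satisfy
\[
|\bar B(k)|\le C\la k\ra^{-1},\qquad|\Gamma_q(k,k')|\le C\la k\ra^{-2}\la k'\ra^{-2}e^{-c\e|k'|}.
\]
As $\e\to0$, locally uniformly with all derivatives,
\[
\bar B\to b_0,\qquad\Gamma_0(k,k')\to b_0(k)^2b_0(k')^2Q(k,k').
\]
Moreover \eqref{Qexp} holds.
\end{Lemma}

\begin{proof}
We have $Le_k=e_k\,u_k(X/\e)$, where $u_k$ is a stationary field which is holomorphic in $k$ in a strip. Apply \eqref{CZ} to $L_0e_k=e_kL_0(k)$ and take expectations. This gives
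\begin{equation}\label{uk}
\|u_k\|_{L^r(\Prob;\Hi)}\le C\|L_0(k)\|,\qquad\|u_k-L_0(k)\|_{L^r(\Prob;\Hi)}\le C\kappa\|L_0(k)\| .
\end{equation}
By \eqref{LB}, in the original variable $x$ and with the original derivative,
\begin{equation}\label{BTh}
\begin{gathered}
\bar B(k)=B_0(k)-\la L_0(\bar k),\E[Vu_k]\ra_\Hi,\\
\Theta_\e(k,k')=\int_{|x|\le1}\la u_{\bar k}(x),\D_0V(x)\,u_{k'}(x)\ra_\Hi\,e^{i\e(k'-k)\cdot x}dx .
\end{gathered}
\end{equation}
The stated bounds follow from \eqref{uk} and \eqref{L0}. By Vitali's theorem it remains to prove pointwise convergence for real $k,k'$.

Let $\mathbf p$ be the generator of the translations in $x$ on $L^2(\Prob)$. Then
\[
u_k=\big(1+K(k+\mathbf p/\e)V\big)^{-1}L_0(k).
\]
For a fixed $p\ne0$, the operator $K(k+p/\e)$ converges to the projection onto the fields $(ip\Phi,\Phi')$, because the boundary term has relative size $\e^2$. For $p=0$, write $\mathbf f=(\mathbf f_h,\mathbf f_3)$, and test the flat problem with constants and with functions that vanish at $y=0$. One finds
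\[
K(k)\mathbf f\to\Big(\frac{k\,\big(k\cdot\int\mathbf f_h\,dy\big)}{1+|k|^2},\ \mathbf f_3\Big),\qquad L_0(k)\to\frac{i(k,0)}{1+|k|^2}.
\]
The kernel of $\mathbf p$ consists of the constants. By the spectral theorem, therefore, $K(k+\mathbf p/\e)$ converges strongly to
\[
\mathbf f\mapsto\Pi\mathbf f+\frac{(k,0)}{1+|k|^2}\,\E\la(k,0),\mathbf f\ra_\Hi .
\]
The Neumann series converges uniformly, so $u_k$ converges in $L^2$ to the solution $u$ of
\[
(1+\Pi V)u=\frac{(k,0)}{1+|k|^2}\Big(i-\E\la(k,0),Vu\ra_\Hi\Big).
\]
By \eqref{omega} this solution is $u=ib_0(k)Uk$. Since $r>4$, the convergence also holds in $L^4$. Passing to the limit in \eqref{BTh}, we get $\bar B\to b_0$, and $\Theta_\e\to b_0(k)b_0(k')\Theta$ in $L^2(\Prob)$.

By \eqref{uk}, $Uk=(k,0)+O(\kappa|k|)$ in $L^4$ on the support of $V$. Also $\int J\,dy=1-\kappa\beta$. Hence, in $L^2(\Prob)$,
\[
\Theta(k,k')=-\kappa\,(k\cdot k')\,Z+O(\kappa^2|k||k'|),\qquad Z=\int\D_0\beta(x)\,dx .
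\]
By \eqref{G1} and stationarity, $\E[Z(1+\N)^{-1}Z]=\sigma_\beta^2$. This proves \eqref{Qexp}.
\end{proof}

We decrease $\kappa_0$ so that $Q(k,k')>0$ whenever the angle between $k$ and $k'$ is at most $\pi/4$. In particular $\nu(k)>0$ for $k\neq0$.

Integration by parts in the noise will produce the random map
\[
\St[T]=\int\tilde\D_sB\;T\;\D_sB\,ds .
\]
For deterministic $T$ we put $\bar\St[T]=\E\,\St[T]$. By \eqref{G1} this equals $\E[WTW]$.

\begin{Lemma}\label{L:S}
If $[T]\prec a$, then $\St[T]=\Oloc(\e^2a)$. If in addition $T$ is deterministic, then $\St[T]-\bar\St[T]=\Oloc(\e^3a)$. If $T=e^{iq\cdot X}t(D)$ with $t$ bounded, then
\begin{equation}\label{Sbar}
\bar\St[T]=e^{iq\cdot X}\tilde t(D),\qquad\tilde t(k)=\frac{\e^2}{(2\pi)^2}\int\Gamma_q(k,k')\,t(k')\,dk' .
\end{equation}
\end{Lemma}

\begin{proof}
The first claim follows from \eqref{H1}. For deterministic $T$, the bounds \eqref{H1} and \eqref{H2} give $\|\one_m\D_{s'}\St[T]\one_n\|_\HS\prec\e^3a\,e^{-c|m-s'|-c|n-s'|}$. The second claim then follows from \eqref{G2}.

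For the third, write $T=(2\pi)^{-2}\int t(k')\,e_{k'+q}\la e_{k'},\cdot\ra\,dk'$. By stationarity,
\[
\E\,\la e_{k''},\tilde\D_sB\,T\,\D_sB\,e_k\ra=e^{-i(k''-k-q)\cdot s}\,\E\,\la e_{k''},\tilde\D_0B\,T\,\D_0B\,e_k\ra .
\]
Integration in $s$ forces $k''=k+q$ and gives \eqref{Sbar}.
\end{proof}

\subsection{Concentration of the resolvent}
Fix a compact interval $I\subset(0,1)$. Let $P(k)$ be a smooth cutoff with values in $[0,1]$, supported in an annulus, and equal to $1$ near $\{b_0\in I\}$. By Lemma~\ref{L:cov}, the following holds for small $\e$. On the support of $P$, the radial derivative of $\bar B$ is at most $-c$, and the level curves of $\bar B$ have curvature bounded from below. On the support of $1-P$, we have $|\bar B-E|\ge c$ for all $E\in I$.

Throughout we take
\begin{equation}\label{range}
z=E+i\alpha,\qquad E\in I,\qquad\e^{2+3\gamma}\le\alpha\le\e^{2-\gamma},
\end{equation}
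and we set
\[
R=(B-z)^{-1},\qquad A=e^{iq\cdot X}g(D),\qquad Y=RAR^* .
\]
Here $|q|\le1$, and $g$ is a fixed function which is bounded with all its derivatives. A bar over $R$ or $Y$ denotes the expectation.

\begin{Lemma}\label{L:conc}
We have
\[
[R]\prec1,\qquad[Y]\prec\e^{-2},\qquad[R-\bar R]\prec\e^{1/2},\qquad[Y-\bar Y]\prec\e^{-3/2}.
\]
For a Schwartz function $f$, we also have $\|R^*f\|\prec\e^{-1}$ and $\la f,(Y-\bar Y)f\ra\prec\e^{-3/2}$.
\end{Lemma}

\begin{proof}
\emph{Step 1: free estimates.} Put $\alpha_1=\e^{2-3\gamma}$, $z_1=E+i\alpha_1$ and $\Lambda=|\bar B-z_1|^{-1/2}$. Let $|f|_4=(\sum_m\|\one_mf\|^4)^{1/4}$. This norm is at most $\|f\|_{L^2}$ and at most $\|f\|_{L^4}$. We claim that
\begin{equation}\label{Lam}
\|\Lambda\|\le\alpha_1^{-1/2},\qquad\|\one_m\Lambda\|^2\le C\log(1/\e),\qquad|\Lambda f|_4\prec\e^{-1/4}\|f\| .
\end{equation}
The part $(1-P)\Lambda$ is bounded on $L^2$, so only $P\Lambda$ matters. The second bound follows from $\int P^2\Lambda^2dk\le C\log(1/\e)$.

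For the third we use the Stein--Tomas theorem \cite[Chapter IX]{St}. It states that $\|\int_Se_kv(k)\,dS\|_{L^6(\R^2)}\le C\|v\|_{L^2(S)}$ for a smooth compact curve $S$ with nonvanishing curvature. The constant is uniform over the level curves of $\bar B$ in the support of $P$. Integrating over these curves and using Cauchy--Schwarz, we get $\|P\Lambda\|^2_{L^2\to L^6}\le C\log(1/\e)$. Interpolation with the first bound gives $\|P\Lambda\|_{L^2\to L^4}\prec\alpha_1^{-1/8}$, which proves \eqref{Lam}.

\emph{Step 2: a factorization.} Let $\one'$ be the sum of the $\one_m$ over $|m|\le\e^{-3}$. Put $B'=\bar B+\one'W\one'$ and $R'(z)=(B'-z)^{-1}$. We apply \eqref{G3} to $Z=\Lambda\one'(B-B_0)\one'\Lambda$. By \eqref{H1} and \eqref{Lam},
\[
\Big\|\int(\D_sZ)^2ds\Big\|\le\|\Lambda\|^2\,\Big\|\int\D_sB\,\one'\Lambda^2\one'\,\D_sB\,ds\Big\|
\le\frac{C\e^{2-2\gamma}\log(1/\e)}{\alpha_1}=C\e^\gamma\log(1/\e).
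\]
The trace of $\int(\D_sZ)^2ds$ is at most $C\e^{-10}$. Taking $j$ large in \eqref{G3}, we find that
\[
\|\Lambda\one'W\one'\Lambda\|\le\tfrac12
\]
outside an event whose probability is smaller than any power of $\e$. This event is negligible, since $\|R\|,\|R'\|\le\alpha^{-1}$.

The operator $\Lambda(\bar B-z_1)\Lambda$ is unitary. Hence $R'(z_1)=\Lambda Z_1\Lambda$ with $\|Z_1\|\le2$. The identity
\[
R'(z)=R'(z_1)+(z-z_1)R'(z_1)^2+(z-z_1)^2R'(z_1)R'(z)R'(z_1)
\]
now gives
\begin{equation}\label{fact}
R'(z)=\Lambda Z_2\Lambda,\qquad\|Z_2\|\le C\alpha_1/\alpha\prec1 .
\end{equation}

The blocks of $B$ and $B'$ decay exponentially. Conjugation by $e^{u\cdot X}$ with $|u|\le c\alpha$ therefore changes these operators by at most $\alpha/2$ in norm. So the blocks of $R$ and $R'$ are bounded by $C\alpha^{-1}e^{-c\alpha|m-n|}$. Since $\alpha^{-1}\le\e^{-2-3\gamma}$ and $R-R'=R(B'-B)R'$, we may replace $R$ by $R'$ in $\one_0R$, $Rf$, $R^*f$, $Yf$ and $Y^*f$. The errors are smaller than any power of $\e$.

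From \eqref{Lam}, \eqref{fact} and stationarity we obtain $[R]\prec1$ and $\|\one_mR\|\prec\e^{-1}$. Hence $[Y]\prec\e^{-2}$ and $\|R^*f\|\prec\e^{-1}$. We also obtain, uniformly over translates of $f$,
\begin{equation}\label{L4}
|Rf|_4+|R^*f|_4\prec\e^{-1/4},\qquad|Yf|_4+|Y^*f|_4\prec\e^{-9/4}.
\end{equation}

\emph{Step 3: fluctuations.} By \eqref{H1}, $\int|\la u,\D_sB\,v\ra|^2ds\le C\e^{2-2\gamma}|u|_4^2|v|_4^2$. Moreover
\begin{equation}\label{DR}
\D_sR=-R\,\D_sB\,R,\qquad\D_sY=-R\,\D_sB\,Y-Y\,\D_sB\,R^* .
\end{equation}
So \eqref{G2} and \eqref{L4} give, for Schwartz functions $f,f'$ and uniformly over their translates,
\[
\la f,(R-\bar R)f'\ra\prec\e^{1/2},\qquad\la f,(Y-\bar Y)f'\ra\prec\e^{-3/2}.
\]
Take for $f,f'$ translates of the convolution kernel of $P$. This bounds the integral kernels, and hence the blocks, of $P(R-\bar R)P$ and $P(Y-\bar Y)P$.

To treat the remaining frequencies, put $N_z=(1-P)(\bar B-z)^{-1}$. Its symbol is bounded with all derivatives, so its blocks decay faster than any power of the distance. We have
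\[
(1-P)R=N_z-N_zWR,\qquad(1-P)Y=N_z(AR^*-WY).
\]
Since $W=\Oloc(\e)$, it follows that $[(1-P)(R-\bar R)]\prec\e$ and $[(1-P)Y]\prec\e^{-1}$. The same bounds hold with $1-P$ on the right. This completes the proof.
\end{proof}

\section{The coherent regime}

\subsection{The self-consistent equation}
We need a stable form of Plemelj's formula.

\begin{Lemma}\label{L:Pl}
Suppose that $\Im p(k)\le-\alpha$, and that $p-(\bar B-E)\prec\e^2$ in $C^2(\operatorname{supp}P)$. Then $\int|P/p|\,dk\prec1$, and for $\phi\in C^1$,
\[
\int\frac{P\phi}{p}\,dk=\int\frac{P\phi}{\bar B-E-i0}\,dk+O_\prec\big(\e^2\|\phi\|_{C^1}\big).
\]
\end{Lemma}

\begin{proof}
Along each ray, $\Re p$ is monotone with derivative bounded away from zero. This gives the first claim. For the second, let $\rho$ be the radial variable and write
\[
\int\frac{P\phi}p\,\rho\,d\rho=-\int\partial_\rho\Big(\frac{P\phi\rho}{\partial_\rho p}\Big)\log p\,d\rho ,
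\]
with the branch of the logarithm on the closed lower half plane. The same formula holds for $\bar B-E-i0$. The first factors differ by $O_\prec(\e^2\|\phi\|_{C^1})$ uniformly. The logarithms are bounded in $L^1$, and they differ by $O_\prec(\e^2)$ in $L^1$.
\end{proof}

Put $\Sigma=\bar\St[\bar R]$ and $p=\bar B-z-\Sigma$, and define
\[
\Sigma_0(k,E)=\frac1{(2\pi)^2}\int\frac{\Gamma_0(k,k')}{\bar B(k')-E-i0}\,dk' .
\]
By Lemma~\ref{L:cov}, $\Sigma_0$ and $\partial_E\Sigma_0$ are $O(\log(1/\e))$ for $E\in I$.

\begin{Prop}\label{P:Dyson}
In the range \eqref{range}, the symbol $\Sigma$ and its derivatives are $\prec\e^2$, and $\Im\Sigma\ge0$. Uniformly in $k$,
\[
\bar R(k)=\frac{1+O_\prec(\e^{1/2})}{p(k)},\qquad\Sigma(k)=\e^2\Sigma_0(k,E)+O_\prec(\e^{5/2}).
\]
\end{Prop}

\begin{proof}
The bounds on $\Sigma$ follow from Lemmas~\ref{L:S} and \ref{L:conc} and from (L1). The sign follows from \eqref{Sbar}, since $\Gamma_0\ge0$ and $\Im\bar R\ge0$. The same lemmas give
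\begin{equation}\label{err1}
\St[R]-\Sigma=\St[R-\bar R]+\big(\St[\bar R]-\bar\St[\bar R]\big)=\Oloc(\e^{5/2}).
\end{equation}
By \eqref{G1} and \eqref{DR}, $\E[WR]=-\E[\St[R]R]$. Taking the expectation of $(\bar B-z+W)R=1$, we obtain
\[
p\,\bar R=1+\E\big[(\St[R]-\Sigma)R\big].
\]
By (L2), the last term has norm $\prec\e^{5/2}\alpha^{-1}\prec\e^{1/2}$. This is the first formula.

Insert it into \eqref{Sbar}. On the support of $1-P$ we have $\bar R=(\bar B-E)^{-1}+O_\prec(\e^{1/2})$, and $\int\Gamma_0\,dk'\prec1$. To the part containing $P$ we apply Lemma~\ref{L:Pl}. This gives the second formula.
\end{proof}

\subsection{Attenuation}
We define
\[
E_*(k)=\bar B(k)-\e^2\Re\Sigma_0(k,\bar B(k)),\qquad\omega_\e(k)=F(E_*(k)).
\]
This makes sense on any compact subset of $\R^2\setminus\{0\}$ when $\e$ is small. We use the definition on annuli that slowly exhaust $\R^2\setminus\{0\}$, and we put $\omega_\e=\omega$ elsewhere.

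\begin{proof}[Proof of Theorem~\ref{T1}(a)]
There are probability measures $\rho_k$ on $[0,1]$ such that $\E\,\phi(B)$ has the symbol $\int\phi\,d\rho_k$ for every bounded Borel function $\phi$. The Stieltjes transform of $\rho_k$ is $\bar R(k)$.

Fix $k\ne0$ and $w$ with $\Im w>0$, and take $z=E_*(k)+\e^2w$. Since $|E-\bar B(k)|\prec\e^2$, Proposition~\ref{P:Dyson} gives
\[
\e^2\bar R(k)=\frac{1+o(1)}{-w-i\Im\Sigma_0(k,\bar B(k))+o(1)} .
\]
We have $|F'(b_0)|=1/(2\omega b_0^2)$. Lemma~\ref{L:cov} therefore gives
\[
\Im\Sigma_0(k,\bar B(k))\to\frac{b_0(k)^4}{4\pi}\int Q(k,k')\,\delta\big(b_0(k')-b_0(k)\big)\,dk'=\frac{\nu(k)}{2|F'(b_0(k))|}.
\]
So, under $\rho_k(db)$, the variable $(b-E_*)/\e^2$ converges in law to a centered Cauchy variable with this half-width. Hence $(F(b)-\omega_\e(k))/\e^2$ converges in law to a centered Cauchy variable of half-width $\nu(k)/2$. The characteristic functions converge locally uniformly, which means that
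\[
e^{i\tau\omega_\e(k)/\e^2}\int e^{-i\tau F(b)/\e^2}\rho_k(db)\to e^{-\tau\nu(k)/2}.
\]
Dominated convergence in $k$ finishes the proof.
\end{proof}

\subsection{Dispersion}
\begin{proof}[Proof of Theorem~\ref{T1}(b)]
Let $S_j(k)$ be the symbol of $\E B^j$. It is smooth and even, and $S_j(0)=1$ because $B$ preserves constants. Let $\mathsf w_0$ and $\mathsf w_1$ be the symbols of $\E[W^2]$ and $\E[W\bar BW]$. They are given by \eqref{Sbar} with $t=1$ and $t=\bar B$. Put
\[
h_\e=S_1/S_2-1 .
\]
Since $S_2=\bar B^2+\mathsf w_0$, we have $h_\e\to\omega^2$ locally uniformly with all derivatives. Also
\[
E_*-\frac{S_2}{S_1}=-\frac{\e^2}{(2\pi)^2}\ \mathrm{p.v.}\!\int\frac{\Gamma_0(k,k')\,\bar B(k')}{\bar B(k)\,\big(\bar B(k')-\bar B(k)\big)}\,dk'=O(\e^2)
\]
by Lemma~\ref{L:cov}, because the integrand decays like $\la k'\ra^{-3}$. Thus $\omega_\e^2=h_\e+O(\e^2)$, locally uniformly in $k\neq0$. It remains to expand $h_\e$.

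We return to the original variables. Let $\mathsf S_j(k,\mu)$ be the symbol of $\E(G+\mu^2)^{-j}$, and put
\[
\mathsf h(k,\mu)=\mu^2h_\mu(k/\mu)=\mathsf S_1/\mathsf S_2-\mu^2 .
\]
Since $\partial_\mu\mathsf S_j=-2j\mu\,\mathsf S_{j+1}$, we have the exact identity
\begin{equation}\label{flow}
\partial_\mu\mathsf h(k,\mu)=4\mu\,\frac{S_1S_3-S_2^2}{S_2^2}\Big(\frac k\mu\Big),
\end{equation}
where the right side is computed at $\e=\mu$.

Expanding $B=\bar B+W$ gives $S_3=\bar B^3+2\bar B\mathsf w_0+\mathsf w_1+\E W^3$. Therefore
\[
S_1S_3-S_2^2=\bar B\,\mathsf w_1+\bar B\,\E W^3-\mathsf w_0^2 .
\]
By (L1), the last two terms and their derivatives are $\prec\e^3$. For the first term we use Lemma~\ref{L:cov}, dominated convergence, and the value $\int_0^\infty\rho^3(1+\rho^2)^{-3}d\rho=\frac14$. We find, locally uniformly with all derivatives,
\[
\e^{-2}\mathsf w_1(k)\to\frac{b_0(k)^2}{(2\pi)^2}\int Q(k,k')\,b_0(k')^3\,dk'=\tfrac14\,b_0(k)^2\chi(k).
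\]
Since $\chi$ and $\omega^2$ are quadratic forms, \eqref{flow} becomes
\begin{equation}\label{flow2}
\partial_\mu\mathsf h(k,\mu)=\mu\,\chi(k)+\mu^{-1}\omega(k)^2\chi(k)+\mu^3\,\mathsf r_\mu(k/\mu),
\end{equation}
where $\mathsf r_\mu\to0$ in $C^4_{\mathrm{loc}}$ as $\mu\to0$.

Fix $k_0>0$ and a small $\mu_0>0$, and let $|k|\le k_0\e$. Take four derivatives of \eqref{flow2} in $k$ and integrate over $\e\le\mu\le\mu_0$. This gives
\[
\nabla^4_k\mathsf h(k,\e)=-\log(1/\e)\,\big(\nabla^4(\omega^2\chi)+o(1)\big).
\]
Two derivatives of \eqref{flow2} at $k=0$ give $\partial_\mu\nabla_k^2\mathsf h(0,\mu)=O(\mu)$. The limit of $\nabla_k^2\mathsf h(0,\mu)=\nabla^2h_\mu(0)$ is $\nabla^2(\omega^2)$, so
\[
\nabla_k^2\mathsf h(0,\e)=\nabla^2(\omega^2)+O(\e^2).
\]
Finally, $\mathsf h(\cdot,\e)$ is even and vanishes at $0$. Taylor's formula for $h_\e(k)=\e^{-2}\mathsf h(\e k,\e)$ yields
\[
h_\e=\omega^2-\e^2\log(1/\e)\,\big(\omega^2\chi+o(1)\big)\qquad\text{for }|k|\le k_0 .\qedhere
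\]
\end{proof}

\section{The kinetic and diffusive regimes}

\subsection{The transport equation on a frequency shell}
On the curve $\{\bar B=E\}$ define
\[
\Col_\e^Ef(k)=\frac1{2\pi}\int\Gamma_0(k,k')\,\big(f(k')-f(k)\big)\,\delta\big(\bar B(k')-E\big)\,dk' .
\]
This is the generator of a jump process with total rate $2\Im\Sigma_0(k,E)$. It is self-adjoint for the measure $\delta(\bar B-E)\,dk$.

\begin{Lemma}\label{L:BS}
In the range \eqref{range}, and for $|q|\le C\e^2$,
\[
\e^2\la\psi_0,Y\psi_0\ra=\frac1{2\pi}\int|\hat\psi_0|^2f_\e\;\delta(\bar B-E)\,dk+O_\prec(\e^{1/2}),
\]
where $f_\e$ is the solution on $\{\bar B=E\}$ of
\begin{equation}\label{shell}
\big(2\alpha\e^{-2}+i\e^{-2}q\cdot\nabla\bar B-\Col_\e^E\big)f_\e=g .
\end{equation}
\end{Lemma}

We first deduce the theorem from this lemma.

\subsection{Proof of Theorem~\ref{T2}}
Expand the observable in a Fourier integral in $X$. By dominated convergence, it suffices to treat
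\[
A=e^{iq\cdot X}g(D),\qquad q=\e^2\vartheta\zeta,
\]
with $\zeta\in\R^2$ fixed. The function $\la\psi,A\psi\ra$ is uniformly bounded in $\tau$, and the exponentials $e^{-\ell\tau}$, $\ell>0$, span a dense subspace of $L^1(0,\infty)$. So we may take $\varphi=\ell e^{-\ell\tau}$. Put $\lambda=\ell\e^2\vartheta^2$ and $w=\varpi-i\lambda/2$. Plancherel's theorem in time gives
\begin{equation}\label{Planch}
\int_0^\infty\lambda e^{-\lambda T}\la\psi_\e,A\psi_\e\ra\,dT=\frac\lambda{2\pi}\int_\R\big\la\psi_0,(H-w)^{-1}A(H-\bar w)^{-1}\psi_0\big\ra\,d\varpi .
\end{equation}

Let $I'\subset(0,\infty)$ be a compact interval whose interior contains $\omega(\operatorname{supp}\hat\psi_0)$. The contribution of $\varpi\notin I'$ is bounded in $L^1(\Prob)$ by
\[
C\int|\hat\psi_0(k)|^2\int\!\!\int_{\varpi\notin I'}\frac{\lambda\,d\varpi}{(F(b)-\varpi)^2+\lambda^2/4}\,\rho_k(db)\,dk .
\]
This tends to zero, because $\rho_k$ concentrates at $b_0(k)$.

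For $\varpi\in I'$, put $z=(1+w^2)^{-1}$ and $\mathsf c=2\varpi(1+\varpi^2)^{-2}$. Then
\[
(H-w)^{-1}=-2wz^2R-2wz+(H+w)^{-1}.
\]
The last two terms are bounded operators. They contribute $O_\prec(\lambda\e^{-1})$ to \eqref{Planch}, by Lemma~\ref{L:conc}. Up to relative errors $O(\lambda^2)$, we have
\[
E=(1+\varpi^2)^{-1},\qquad\alpha=\mathsf c\lambda/2,\qquad|2wz^2|=\mathsf c .
\]
In particular \eqref{range} holds for small $\e$, with a suitable $I$. Set $v_\e=-\nabla\bar B/\mathsf c$ and $\Col_\e=\Col_\e^E/\mathsf c$. By Lemma~\ref{L:BS}, the integrand on the right of \eqref{Planch}, including the factor $\lambda/2\pi$, equals
\begin{equation}\label{integrand}
\frac1{(2\pi)^2}\int|\hat\psi_0|^2\;\ell\vartheta^2\,\mathcal T_\e^{-1}g\;\,\mathsf c\,\delta(\bar B-E)\,dk+O_\prec(\e^{1/2}),
\qquad\mathcal T_\e=\ell\vartheta^2-i\vartheta\,\zeta\cdot v_\e-\Col_\e .
\end{equation}
Parametrize the curves by the polar angle. By Lemma~\ref{L:cov}, uniformly for $\varpi\in I'$,
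\[
\mathsf c\,\delta(\bar B-E)\,dk\to\delta(\omega-\varpi)\,dk,\qquad v_\e\to\nabla\omega,\qquad\Col_\e\to\Col .
\]
Here the densities and the kernels converge uniformly.

\emph{Case} (a). Here $\vartheta=1$. Integrating \eqref{integrand} over $\varpi$, we find that \eqref{Planch} converges in $L^1(\Prob)$ to
\[
\frac1{(2\pi)^2}\int|\hat\psi_0|^2\;\ell\,\big(\ell-i\zeta\cdot\nabla\omega-\Col\big)^{-1}g\;dk .
\]
By duality, this is $\int\ell e^{-\ell\tau}\int e^{i\zeta\cdot X}g(k)\,f(\tau,dX,dk)\,d\tau$, where $f$ solves the transport equation.

\emph{Case} (b). We work in $L^2$ of the curve. The operator $\Col$ is the sum of a compact operator and multiplication by $-\nu<0$. Its kernel consists of the constants, because $Q>0$ near the diagonal. Hence $\Col$ has a spectral gap, and so does $\Col_\e$, uniformly for small $\e$ and $\varpi\in I'$.

Decompose $L^2$ into the constants and the functions of mean zero. The block of $\mathcal T_\e$ on the second space has the inverse $(-\Col_\e)^{-1}+O(\vartheta)$. The off-diagonal blocks are $O(\vartheta)$. Since $\bar B$ is even, $v_\e$ has mean zero. The Schur complement on the constants is therefore
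\[
\vartheta^2\Big(\ell+\big\la\zeta\cdot\nabla\omega\;(-\Col)^{-1}\zeta\cdot\nabla\omega\big\ra_\varpi+o(1)\Big).
\]
The kernel $Q(k,k')$ is even in $k'$, while $\nabla\omega/\nu$ is odd. Thus $-\Col(\nabla\omega/\nu)=\nabla\omega$, and the average above equals $\zeta\cdot\mathbb D(\varpi)\zeta$. It follows that, in $L^2$,
\[
\ell\vartheta^2\,\mathcal T_\e^{-1}g\to\frac{\ell\,\la g\ra_\varpi}{\ell+\zeta\cdot\mathbb D(\varpi)\zeta}.
\]
Inserting this into \eqref{integrand} and integrating over $\varpi$, we obtain the Fourier--Laplace transform of the solution of the heat equation. \qed

\subsection{Proof of the above lemma}
By Lemma~\ref{L:conc} we may replace $Y$ by $\bar Y$. By stationarity, $e^{-iq\cdot X}\bar Y$ commutes with translations. We can therefore write
\[
\bar Y=e^{iq\cdot X}\mathsf y(D),\qquad A+\bar\St[\bar Y]=e^{iq\cdot X}u(D).
\]
By \eqref{Sbar},
\begin{equation}\label{udef}
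u(k)=g(k)+\frac{\e^2}{(2\pi)^2}\int\Gamma_q(k,k')\,\mathsf y(k')\,dk' .
\end{equation}
Since $[\bar Y]\prec\e^{-2}$, Lemma~\ref{L:S} and (L1) show that $u$ and its derivatives are $\prec1$. As in \eqref{err1}, we also have
\begin{equation}\label{err2}
\St[Y]-\bar\St[\bar Y]=\Oloc(\e^{1/2}).
\end{equation}

Take the expectation of $(\bar B-z+W)Y=AR^*$, and use \eqref{G1} and \eqref{DR}. This gives
\[
(\bar B-z)\bar Y=A\bar R^*+\E\big[\St[R]\,Y\big]+\E\big[\St[Y]\,R^*\big].
\]
We replace $\St[R]$ by $\Sigma$ and $\St[Y]$ by $\bar\St[\bar Y]$. We have $\|Y\|\le C\alpha^{-2}$ and $\|R\|\le\alpha^{-1}$. So, by \eqref{err1}, \eqref{err2} and (L2), both errors have norm $\prec\e^{-3/2}$. We then use Proposition~\ref{P:Dyson} for $\bar R^*$ and pass to symbols. The result is
\begin{equation}\label{y}
\mathsf y(k)=\frac{u(k)}{p(k+q)\,\overline{p(k)}}+\frac{O_\prec(\e^{-3/2})}{p(k+q)} .
\end{equation}
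In particular $\e^2\mathsf y\prec\e^{1/2}$ on the support of $1-P$.

Put $d(k)=i\e^{-2}\big(p(k+q)-\overline{p(k)}\big)$. Since $\Im\Sigma\ge0$, we have $\Re d\ge2\alpha\e^{-2}\ge\e^{3\gamma}$. The function $d$ and its gradient are $\prec1$. Hence $f:=u/d$ is $\prec1$ in $C^1$. By Proposition~\ref{P:Dyson},
\begin{equation}\label{d}
d(k)=2\alpha\e^{-2}+i\e^{-2}q\cdot\nabla\bar B(k)+2\Im\Sigma_0(k,E)+O_\prec(\e^{1/2}).
\end{equation}
The first term of \eqref{y} satisfies
\[
\frac{\e^2u(k)}{p(k+q)\,\overline{p(k)}}=if(k)\Big(\frac1{\overline{p(k)}}-\frac1{p(k+q)}\Big).
\]
Lemma~\ref{L:Pl} applies both to $p$ and to $p(\cdot+q)$. The two principal values cancel. For every $\phi$ which is $\prec1$ in $C^1$, we obtain
\begin{equation}\label{test}
\e^2\int P\phi\,\mathsf y\,dk=2\pi\int\phi f\,\delta(\bar B-E)\,dk+O_\prec(\e^{1/2}).
\end{equation}

Apply \eqref{test} in \eqref{udef}, with $\phi=\Gamma_q(k,\cdot)$. By Lemma~\ref{L:cov}, $\Gamma_q=\Gamma_0+O(\e^2)$ and $\int|\Gamma_q|\,dk'\prec1$. Therefore
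\[
d(k)f(k)=g(k)+\frac1{2\pi}\int\Gamma_0(k,k')f(k')\,\delta\big(\bar B(k')-E\big)\,dk'+O_\prec(\e^{1/2}).
\]
By \eqref{d}, this says that $f$ satisfies \eqref{shell} with an error $O_\prec(\e^{1/2})$. Because $\Col_\e^E$ is a Markov generator, the operator in \eqref{shell} has an inverse on $L^\infty$ of norm at most $\e^2/(2\alpha)\prec1$. So $f=f_\e+O_\prec(\e^{1/2})$ on the curve.

Finally,
\[
\la\psi_0,\bar Y\psi_0\ra=(2\pi)^{-2}\int\overline{\hat\psi_0(k+q)}\,\hat\psi_0(k)\,\mathsf y(k)\,dk ,
\]
and one more application of \eqref{test} proves the lemma. \qed

\section{Remarks on the expectation of solutions}

Conservation of energy turns Theorem~\ref{T1}, which concerns the mean wave, into a statement about the solution itself.

\begin{Cor}
Let $\psi_0\in L^2$. Locally uniformly in $\tau\ge0$,
\begin{equation}\label{var}
\E\big\|\psi_\e(\tau/\e^2)-\E\psi_\e(\tau/\e^2)\big\|^2\to\frac1{(2\pi)^2}\int\big(1-e^{-\tau\nu(k)}\big)|\hat\psi_0(k)|^2\,dk .
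\end{equation}
If $T=o(\e^{-2})$, then $\E\|\psi_\e(T)-e^{-iT\omega_\e(D)}\psi_0\|^2\to0$. If $T=s\,\e^{-2}/\log(1/\e)$ with $s$ bounded, then
\[
\E\Big\|\psi_\e(T)-\exp\Big(-iT\omega(D)+\frac{is}2\,\omega(D)\chi(D)\Big)\psi_0\Big\|^2\to0 .
\]
\end{Cor}

\begin{proof}
The left side of \eqref{var} equals $\|\psi_0\|^2-\|\E\psi_\e\|^2$, so \eqref{var} follows from Theorem~\ref{T1}(a). The other two statements follow by letting $\tau\to0$ and using Theorem~\ref{T1}(b).
\end{proof}

In physical time, the homogenized wave equation is thus accurate for $t\ll\e^{-3}/\log(1/\e)$, and it ceases to be accurate at that scale. The dispersion which appears there is fixed by $Q$. The classical dispersion, due to the finite depth, is smaller by a logarithm. The mean is the best deterministic approximation in mean square. Hence \eqref{var} shows that at $t\sim\e^{-3}$ no deterministic model, whatever its coefficients, approximates the solution in energy norm.

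We close with the limits of what has been proved. The equations are linearized, and we make no claim about the interaction of scattering with the KP nonlinearity. The bottom is a smooth functional of a Gaussian noise. Its amplitude, although independent of $\e$, must be small enough for \eqref{CZ} and for the positivity of $Q$ near the diagonal. The convergence in Theorem~\ref{T2} is weak in time. Finally, diffusion is established only up to $t=\e^{-3-2\gamma}$, and nothing is asserted about later times.

\end{document}
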